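\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\TF}{{\rm TF}}
\title{The energy of bulk matter in self-generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $K$ nuclei of charge $Z$ and any number of spin-$1/2$ electrons coupled to a classical magnetic field. The total energy is minimized over the electron state, the field and the positions of the nuclei. We prove that the energy per nucleus is $-e_\TF Z^{7/3}+SZ^2+o(Z^2)$ as $Z\to\infty$ with $Z\alpha^2$ fixed, where $\alpha$ is the fine structure constant, and that the error is independent of $K$. Thus the optimal constant in the stability of matter agrees with the energy of a single atom up to and including the Scott term. This holds for every $Z\alpha^2$ below the value at which zero modes make an atom collapse. Two remainder terms in the lower bound show that the atoms stay apart and that the field is confined to their cores.
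\end{abstract}

\section{Introduction}

Stability of matter asserts that the energy per particle of a Coulomb system has a lower bound which does not depend on the size of the system. It does not say what the best such bound is. In this paper we find it to two orders in the nuclear charge, for electrons with spin that interact with the magnetic field they generate.

Let $\cA$ be the space of vector potentials $A\in L^6(\R^3;\R^3)$ with $\nabla\otimes A\in L^2$, and let $B=\nabla\times A$. The operator $D_A=\sigma\cdot(-i\nabla+A)$ is self-adjoint on $H^1(\R^3;\C^2)$, and $C_0^\infty$ is a core. For nuclei at distinct points $R_1,\dots,R_K$ the Coulomb potential is
\[
V=-\sum_{i=1}^N\sum_{k=1}^K\frac Z{|x_i-R_k|}+\sum_{i<j}\frac1{|x_i-x_j|}+\sum_{k<l}\frac{Z^2}{|R_k-R_l|}.
\]
A normalized antisymmetric $N$-electron wave function $\Psi\in H^1$ has the energy
\[
\cE(\Psi,A,R)=\sum_{i=1}^N\|D_{A,i}\Psi\|^2+\langle\Psi,V\Psi\rangle+\beta\int B^2,\qquad \beta=\frac1{8\pi\alpha^2}.
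\]
We study
\[
E_K(Z,\beta)=\inf_{N,\Psi,A,R}\cE(\Psi,A,R).
\]
The relevant coupling parameter is $b=\beta/Z=(8\pi Z\alpha^2)^{-1}$.

It cannot be too small, because $D_A$ may have zero modes \cite{LY}. With $P_A$ the projection onto $\ker D_A$, put
\begin{equation}\label{bc}
b_c=\sup_{A\in\cA,\ B\ne0}\frac{\tr(P_A|x|^{-1}P_A)}{\int B^2}.
\end{equation}
This number is positive and finite (Appendix~\ref{app}). For $b<b_c$ a heavy atom collapses into the zero modes.

For $b>b_c$ a single atom gives $E_K\le KE_1$, and the question is how much more a large system can gain. Nuclei may cluster, electrons may accumulate, and a field extending over many atoms may lower the energy of all of them. We show that these effects together gain only $o(Z^2)$ per nucleus. This is smaller than the Scott term, which is the first term that can depend on the field.

\subsection{Earlier work}

The role of zero modes in the one-electron atom was found by Fr\"ohlich, Lieb and Loss \cite{FLL}. Stability of matter with a self-generated field is due to Fefferman \cite{F} and to Lieb, Loss and Solovej \cite{LLS}. The latter prove it for $Z\alpha^2\le0.041$ and $\alpha\le0.06$, with a constant that is not optimal. See \cite{RSS} for a recent account and an extension to non-abelian fields.

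Our starting point is the paper \cite{EFS1} by Erd\H os, Fournais and Solovej. It treats stability and Weyl asymptotics of the corresponding one-body problem, with large atoms as the intended application. For such atoms the Thomas--Fermi term was obtained in \cite{ES}. The Scott term was obtained in \cite{EFS3}, which is the closest predecessor of our result, and Ivrii \cite{Iv} improved the error. These results require $Z\alpha^2$ to be small. They concern a fixed number of nuclei, and in \cite{EFS3} the nuclei are assumed to be at distances of order $Z^{-1/3}$.

Without magnetic fields, Thomas--Fermi asymptotics goes back to Lieb and Simon \cite{LS}, and Thirring \cite{T} gave a lower bound with the Thomas--Fermi constant. The Scott correction was proved for atoms in \cite{H,SW}, for molecules in \cite{IS}, and for matter by Balodis \cite{Ba}.

Our proof does not use molecular Thomas--Fermi theory. Instead we prove a screened version of the electrostatic inequalities of Baxter \cite{Bax} and Lieb and Yau \cite{LYau}. It reduces the problem to electrons that see only the Thomas--Fermi potential of the nearest atom, and it leaves a repulsion between neighbouring atoms. This repulsion pays for all errors caused by the geometry. Near the nuclei we use a compactness argument which extends that of \cite{FLL} to arbitrarily many electrons. Elsewhere we use the multiscale method of \cite{IS,SS,EFS3}.

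\section{Results}

Let $E^\TF=-e_\TF Z^{7/3}$ be the Thomas--Fermi energy of a neutral atom.

\begin{theorem}[Energy per nucleus]\label{main}
There is a concave nondecreasing function $S:(b_c,\infty)\to\R$ such that for every $b>b_c$
\[
\lim_{Z\to\infty}\ \sup_{K\ge1}\ \frac1{Z^2}\left|\frac{E_K(Z,bZ)}K+e_\TF Z^{7/3}-S(b)Z^2\right|=0 .
\]
The same holds if $Z$ is an integer and only neutral systems, $N=KZ$, are admitted. If $b<b_c$, then $E_K(Z,bZ)=-\infty$ for all $K$ and all large $Z$.
\end{theorem}

The lower bound holds in a stronger form. Set
\[
d(x)=\min_k|x-R_k|,\qquad d_k=\tfrac12\min_{l\ne k}|R_k-R_l|,\qquad g(t)=\min\{Z^2t^{-1},t^{-7}\},
\]
with $d_1=\infty$ if $K=1$.

\begin{theorem}[No binding at the order of the Scott term]\label{lower}
There is a universal $c>0$ with the following property. Given $b>b_c$ and $\epsilon>0$, there are $Z_0$ and $\Lambda_*$ such that for $Z\ge Z_0$, $\beta=bZ$ and all $N,K,\Psi,A,R$,
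\[
\cE(\Psi,A,R)\ge K\big(E^\TF+(S(b)-\epsilon)Z^2\big)+c\sum_{k=1}^Kg(d_k)+\frac\beta4\int_{d(x)>\Lambda_*/Z}B^2 .
\]
\end{theorem}

{\it Remark 1.} The function $S$ is given by the one-body formula \eqref{S}. For large $b$, comparison with \cite[Theorem 1.1]{EFS3} shows that $S(b)$ is twice their Scott function at $\kappa=1/b$.

{\it Remark 2.} Consider states with $\cE\le E_K+o(Z^2)K$. For each fixed $C$, all but $o(K)$ nuclei have $d_k\ge CZ^{-2/7}$, which is much larger than the size $Z^{-1/3}$ of an atom. The field energy at distance more than $\lambda/Z$ from the nuclei is $o(Z^2)K$ if $\lambda\to\infty$, however slowly. The first remainder is a many-body version of Teller's no-binding theorem \cite{LS}, with the power $-7$ that Brezis and Lieb \cite{BL} found in Thomas--Fermi theory.

{\it Remark 3.} The ground state energy is concave in each nuclear charge and nondecreasing in $\beta$. Hence $\cE\ge-(e_\TF+o(1))Z^{7/3}K$ also when the charges are arbitrary numbers in $[0,Z]$ and $\beta\ge bZ$. By Appendix~\ref{app}, every $Z\alpha^2\le0.68$ is covered once $Z$ is large.

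{\it Remark 4.} We obtain no rate for the error and no result at $b=b_c$. We also do not settle the conjecture in \cite[Remark 3]{EFS1}, that the Weyl term is correct for the Schr\"odinger operator uniformly in $\beta\ge0$.

\section{Stability near a nucleus}

We write $\cB(y,R)$ for balls, $\cB(R)=\cB(0,R)$, and
\[
F_\Omega(A)=\int_\Omega|\nabla\otimes A|^2,\qquad F(A)=F_{\R^3}(A).
\]
Then $\int B^2\le F(A)$, with equality if $\nabla\cdot A=0$. The latter can always be arranged by a gauge transformation.

A density matrix is an operator $\Gamma=\sum\lambda_j|f_j\rangle\langle f_j|$ on $L^2(\R^3;\C^2)$ with $0\le\Gamma\le1$ and $\tr(1-\Delta)\Gamma<\infty$. We set
\[
\rho=\sum\lambda_j|f_j|^2,\qquad \tau=\sum\lambda_j|D_Af_j|^2,\qquad T_A(\Gamma)=\int\tau .
\]
The magnetic Lieb--Thirring inequality of \cite{LLS} (see \cite[Theorem 3.1]{EFS1}) and Young's inequality give, for $U\ge0$ and $\lambda,\eta>0$,
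\begin{equation}\label{LLS}
\int U\rho\le\lambda T_A(\Gamma)+C\lambda^{-3/2}\int U^{5/2}+\eta F(A)+C\eta^{-3}\int U^4 .
\end{equation}

\begin{proposition}\label{key}
For each $b>b_c$ there is $C_b$ such that for all $A\in\cA$, all $\Gamma$ and all $R>0$,
\[
\int_{\cB(R)}\frac\rho{|x|}\le bF(A)+C_b\big(R\,T_A(\Gamma)+R^{-1}\big).
\]
\end{proposition}

\begin{proof}
Otherwise the inequality fails with the constant $n$ for some $A_n,\Gamma_n,R_n$. All terms scale alike under dilations, so we may assume that the left side equals $1$. With $T_n=T_{A_n}(\Gamma_n)$ we then have
\[
F(A_n)\le1/b,\qquad R_n\ge n,\qquad R_nT_n\le1/n .
\]
Along a subsequence, $A_n\to A$ weakly in $\cA$ and strongly in $L^2_{\rm loc}$, and $\Gamma_n\to\Gamma$ weakly as bounded operators. For $f\in C_0^\infty$ we have $D_{A_n}f\to D_Af$ in $L^2$ and
\[
\langle D_{A_n}f,\Gamma_nD_{A_n}f\rangle\le T_n\|f\|^2\to0 .
\]
Thus $\Gamma$ vanishes on the range of $D_A$, and $0\le\Gamma\le P_A$. If $B=0$ then $P_A=0$. So in all cases \eqref{bc} gives $\int\rho/|x|\le b_c/b$, where $\rho$ is the density of $\Gamma$.

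Fix $\ell\ge1$. Apply \eqref{LLS} with $U=|x|^{-1}1_{\{\ell<|x|<R_n\}}$, $\lambda=R_n$ and $\eta=\ell^{-1/4}$. This gives
\[
\int_{\ell<|x|<R_n}\frac{\rho_n}{|x|}\le\frac Cn+C\ell^{-1/4}.
\]
Let $\chi\in C_0^\infty$ be equal to $1$ on $\cB(\ell)$. By \eqref{LLS} the integral of $\rho_n$ over $\operatorname{supp}\chi$ is bounded in $n$, and hence so is $T_{A_n}(\chi\Gamma_n\chi)$. The H\"older and Sobolev inequalities give $\|\nabla f\|\le2\|D_Af\|+CF(A)\|f\|$. Therefore $(1-\Delta)^{1/2}\chi\Gamma_n\chi(1-\Delta)^{1/2}$ is bounded in trace norm, and it converges weak-$*$ to the same expression with $\Gamma$. Since $(1-\Delta)^{-1/2}|x|^{-1}1_{\cB(\ell)}(1-\Delta)^{-1/2}$ is compact,
\[
\int_{\cB(\ell)}\rho_n/|x|\to\int_{\cB(\ell)}\rho/|x| .
\]
Altogether $1\le b_c/b+C\ell^{-1/4}$, which is false for large $\ell$.
\end{proof}

Fix a smooth radial $\theta$ with $0\le\theta\le1$, equal to $1$ on $\cB(1/2)$ and supported in $\cB(1)$, such that $\sqrt{1-\theta^2}$ is smooth. Let $\theta_R=\theta(\cdot/R)$.

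To cut off a field, let $a$ be the mean of $A$ over the shell $\Sigma_R=\{R/4<|x|<2R\}$ and put $A^R=\theta_{2R}(A-a)$. Then $A^R=A-a$ on $\cB(R)$, and the constant $a$ is removed by the gauge transformation $e^{ia\cdot x}$. By Poincar\'e's inequality,
\begin{equation}\label{cut}
F_{\{|x|>R/4\}}(A^R)\le CF_{\Sigma_R}(A),\qquad F(A^R)\le F_{\cB(R)}(A)+CF_{\Sigma_R}(A).
\end{equation}
The shells $\Sigma_{8^iR}$, $i\in\mathbb Z$, are disjoint.

\begin{corollary}\label{local}
For each $b>b_c$ there is $C_b$ such that for every ball $\cB=\cB(y,R)$,
\[
\int_\cB\frac\rho{|x-y|}\le bF_\cB(A)+C_b\Big(R\int_\cB\tau+R^{-1}\int_\cB\rho+R^{-1}\Big).
\]
\end{corollary}

\begin{proof}
Let $y=0$ and $b_c<b_1<b$. Choose $m$ with $b_1(1+C/m)\le b$, where $C$ is the constant in \eqref{cut}. For one of the radii $t=8^{-i}R$, $1\le i\le m$, we have $F_{\Sigma_t}(A)\le F_\cB(A)/m$. Apply Proposition~\ref{key} with $b_1$, the radius $t/2$, the field $A^t$ and the gauge transform of $\theta_t\Gamma\theta_t$. The kinetic energy of this state is at most $2\int_\cB\tau+Ct^{-2}\int_\cB\rho$. On $\cB\setminus\cB(t/2)$ use $|x|^{-1}\le2\cdot8^m/R$.
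\end{proof}

\begin{lemma}\label{crude}
Let $b>b_c$, $\delta>0$, $Z>0$ and $\Lambda\ge1$, and let $\cC$ be a subset of the nuclei. Suppose that $\rho$ is supported in the set $\Omega$ of points with $d(x)\le\Lambda/Z$ whose nearest nucleus belongs to $\cC$. Put $\cB_k=\cB(R_k,\min\{d_k,1/Z\})$. Then
\begin{multline*}
T_A(\Gamma)-\int\Big(\frac Zd+\frac{Z^2}\Lambda\Big)\rho+bZ\sum_{k\in\cC}F_{\cB_k}(A)+\delta ZF(A)\\
\ge-C_{b,\delta}\sum_{k\in\cC}\Big(Z^2\Lambda^{1/2}+\frac Z{d_k}\Big).
\end{multline*}
\end{lemma}

\begin{proof}
By scaling we may take $Z=1$. Apply Corollary~\ref{local} in the disjoint balls $\cB(R_k,t_k)$, where $t_k=\min\{d_k,1,1/(2C_b)\}$. This uses at most half of $T_A(\Gamma)$ and produces the constant $C\sum_\cC t_k^{-1}$.

What remains is a potential $U$ on $\Omega$ with $U\le C/\max\{|x-R_k|,t_k\}$ where $R_k$ is the nearest nucleus. So $\int U^{5/2}\le C|\cC|\Lambda^{1/2}$ and $\int U^4\le C\sum_\cC t_k^{-1}$. Now use \eqref{LLS} with $\lambda=1/2$ and $\eta=\delta$.
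\end{proof}

Define the hydrogenic functional
\[
J_b(A,\Gamma)=T_A(\Gamma)-\int\frac\rho{|x|}+bF(A).
\]
Lemma~\ref{crude} for one nucleus, with a slightly smaller $b$, shows that for $b>b_c$
\begin{equation}\label{J}
J_b(A,\Gamma)\ge\Lambda^{-1}\tr\Gamma-C_b\Lambda^{1/2}\qquad\text{if }\operatorname{supp}\rho\subset\cB(\Lambda),\ \Lambda\ge1 .
\end{equation}

\section{Reduction to local one-body problems}

Let $\cD(\mu)=\frac12\iint|x-y|^{-1}d\mu(x)d\mu(y)$ and $L=2/(15\pi^2)$. The Thomas--Fermi potential $\phi$ of a neutral atom is radial, and we also regard it as a function of $t=|x|$. With $\rho^\TF=\phi^{3/2}/(3\pi^2)$ one has $\int\rho^\TF=Z$ and
\[
\phi=Z|x|^{-1}-\rho^\TF*|x|^{-1},\qquad E^\TF=-L\int\phi^{5/2}-\cD(\rho^\TF).
\]
We use the following standard estimates; see \cite{LS} and \cite[Theorem 7]{SS}. The last one follows from Newton's theorem.
\begin{equation}\label{TF}
\begin{gathered}
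c\le\frac{\phi(t)}{\min\{Z/t,\,t^{-4}\}}\le C,\qquad 0\le\frac Zt-\phi(t)\le CZ^{4/3},\\
|\partial^n\phi|\le C_n\phi\,|x|^{-|n|},\qquad \frac{\phi(t)}t\le-\phi'(t)\le\frac Z{t^2}.
\end{gathered}
\end{equation}

\subsection{A screened electrostatic inequality}

\begin{lemma}\label{electro}
Let $\mu\ge0$ be a finite radial measure with bounded continuous potential, and let $w=Z|x|^{-1}-\mu*|x|^{-1}$. Let $0<s<1$, and let $m_x$ be the uniform probability measure on the sphere with centre $x$ and radius $s\,d(x)$. Then
\[
V\ge-\sum_{i=1}^N\Big(\int w(d(y))\,dm_{x_i}(y)+\frac1{2s\,d(x_i)}\Big)-K\cD(\mu)+\sum_{k=1}^K\frac1{8\pi}\int_{y_1>d_k}|\nabla w(y)|^2dy .
\]
\end{lemma}

\begin{proof}
Take $a>0$ smaller than all $d_k$ and all $(1-s)d(x_i)$. Let $\nu$ be the uniform probability measure on the sphere $|x|=a$, and let $\nu_k$ be its translate to $R_k$. Put $\omega=Z\sum_k\nu_k-\sum_im_{x_i}$. Smearing the charges in this way lowers the electron repulsion and does not change the other interactions. Hence
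\[
V\ge\cD(\omega)-K\cD(Z\nu)-\sum_i\frac1{2s\,d(x_i)} .
\]
For any continuous $W$ that vanishes at infinity and has $\nabla W\in L^2$, completing the square gives
\[
\cD(\omega)\ge\int W\,d\omega-\frac1{8\pi}\int|\nabla W|^2 .
\]
Choose $W(x)=w_a(d(x))$, where $w_a=(Z\nu-\mu)*|x|^{-1}$. Note that $w_a=w$ for $|x|\ge a$.

On the Voronoi cell of $R_k$ we have $W=w_a(\cdot-R_k)$. This cell contains the support of $\nu_k$, and its complement contains a half-space at distance $d_k$ from $R_k$. Therefore
\[
\int W\,d\nu_k=\int w_a\,d\nu,\qquad
\int|\nabla W|^2\le\sum_k\Big(\int|\nabla w_a|^2-\int_{y_1>d_k}|\nabla w|^2\Big).
\]
It remains to observe that $Z\int w_a\,d\nu-\frac1{8\pi}\int|\nabla w_a|^2=\cD(Z\nu)-\cD(\mu)$.
\end{proof}

From now on let
\[
u(t)=\phi(t)+5Z^{1/2}/t,\qquad Z'=Z+5Z^{1/2},
\]
so that $Z'/t-CZ^{4/3}\le u(t)\le Z'/t$.

\begin{corollary}\label{onebody}
There is a universal $c_1>0$ such that for large $Z$
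\[
V\ge-\sum_iu(d(x_i))1_{\{d(x_i)<1\}}-K\big(\cD(\rho^\TF)+CZ^{3/2}\big)+c_1\sum_kg(d_k).
\]
\end{corollary}

\begin{proof}
Take $s=Z^{-1/2}$. Let $\mu$ be $\rho^\TF$ plus a charge $q=12Z^{1/2}$ spread uniformly over the unit sphere. Then $w=\phi-q\min\{1,1/t\}$ and $\cD(\mu)\le\cD(\rho^\TF)+qZ+q^2$.

On the support of $m_x$ we have $|d(y)-d(x)|\le s\,d(x)$. By \eqref{TF}, the one-body term in Lemma~\ref{electro} is therefore at most $u(d)-q\min\{1,1/(2d)\}$. This is nonpositive for $d\ge1$.

Finally, $|\nabla w|^2\ge\frac12|\nabla\phi|^2-q^2|x|^{-4}1_{\{|x|>1\}}$, and \eqref{TF} gives $\int_{y_1>t}|\nabla\phi|^2\ge c\,g(t)$.
\end{proof}

The extra charge $q$ removes the Coulomb tail of the one-body potential. This is why our bounds do not depend on $N$.

\subsection{Localization and semiclassics}\label{part}

Let $r>0$ be small. The function $\ell(x)=\frac1{100}\max\{d(x),r/4\}$ has Lipschitz constant $1/100$. By the Whitney construction \cite[Section 1.4]{Ho} there are points $x_j$, radii $\ell_j=\ell(x_j)$ and real functions $\omega_j\in C_0^\infty(\cB(x_j,\ell_j))$ with
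\[
\sum_j\omega_j^2=1,\qquad|\partial^n\omega_j|\le C_n\ell_j^{-|n|},
\]
such that the balls $\cB(x_j,2\ell_j)$ have bounded overlap. All these constants are universal.

Given a set $\cI$ of nuclei with $d_k\ge2r$, put
\[
\theta_k=\theta_r(\cdot-R_k)\quad(k\in\cI),\qquad\psi_j=\omega_j\prod_{k\in\cI}\sqrt{1-\theta_k^2}.
\]
Then $\sum_\cI\theta_k^2+\sum_j\psi_j^2=1$ and $|\partial^n\psi_j|\le C_n\ell_j^{-|n|}$.

Call $j$ \emph{near} if $d(x_j)<r/4$, \emph{far} if $d(x_j)>2$, and \emph{intermediate} otherwise. If $j$ is near and the nucleus closest to $x_j$ is in $\cI$, then $\psi_j=0$. For each $k$ and $t$, only a bounded number of intermediate $j$ have $d(x_j)=|x_j-R_k|\in[t,2t]$.

We use two known results. Let $\psi\in C_0^\infty(\cB(y,\ell))$ be real and let $W\ge0$ be smooth on the closed ball. Assume
\[
|\partial^n\psi|\le C_n\ell^{-|n|},\qquad|\partial^nW|\le C_nf^2\ell^{-|n|},\qquad f\ell\ge c_0 .
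\]
In both results the constant $C$ depends only on $c_0$ and finitely many $C_n$.

\begin{theorem}[{\cite[Theorem 3.1]{EFS2}, restated in \cite[Section 2]{EFS3}}]\label{sc1}
There is a universal $\varepsilon\in(0,1]$ such that, if $\beta'\ge c_0f^2\ell$ and $\nabla\cdot A=0$, then for all $\Gamma$
\[
T_A(\psi\Gamma\psi)-\int W\psi^2\rho+\beta'F_{\cB(y,2\ell)}(A)\ge-L\int\psi^2W^{5/2}-Cf^{4-\varepsilon}\ell^{2-\varepsilon}.
\]
\end{theorem}

\begin{theorem}[{\cite[Section 4]{SS}}, after rescaling]\label{sc2}
There is an operator $0\le\gamma\le1$ on $L^2(\R^3)$ such that
\[
2\tr\big[\psi(-\Delta-W)\psi\gamma\big]\le-L\int\psi^2W^{5/2}+Cf^{19/5}\ell^{9/5},
\]
and $|2\rho_\gamma-W^{3/2}/(3\pi^2)|\le Cf^{21/10}\ell^{-9/10}$ on $\cB(y,\ell)$.
\end{theorem}

Averaging $\gamma$ with its complex conjugate, we may take $\gamma$ real.

\section{Upper bound in Theorem~\ref{main}}

Put $w_\Lambda=L\int\theta_\Lambda^2|x|^{-5/2}$.

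\begin{proposition}\label{upper}
There is a universal $C_0$ with the following property. Let $b>0$, $M\ge1$ and $\Lambda\ge(10M)^{10}$. Let $A\in\cA$ vanish outside $\cB(2\Lambda)$, and let $\Gamma$ be a density matrix. Then
\begin{equation}\label{trial}
\limsup_{Z\to\infty}\frac{E_1(Z,bZ)-E^\TF}{Z^2}\le J_b(A,\theta_\Lambda\Gamma\theta_\Lambda)+w_\Lambda+C_0\Big(MF_{\{|x|>\Lambda/4\}}(A)+\frac1M\Big).
\end{equation}
The same bound holds for the neutral atom.
\end{proposition}

\begin{proof}
Let $r=\Lambda/Z$ and $A_Z(x)=ZA(Zx)$. Let $\Gamma_{\rm in}\le\theta_r^2$ be the dilation of $\theta_\Lambda\Gamma\theta_\Lambda$ to the scale $1/Z$, with density $\rho_{\rm in}$. The data $A,\Gamma,\Lambda$ stay fixed as $Z\to\infty$. Hence $\cD(\rho_{\rm in})=O(Z)$, and by \eqref{TF}
\begin{equation}\label{in}
T_{A_Z}(\Gamma_{\rm in})-\int\phi\rho_{\rm in}+bZF(A_Z)\le Z^2J_b(A,\theta_\Lambda\Gamma\theta_\Lambda)+O(Z^{4/3}).
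\end{equation}

\emph{The outer electrons.} Use the partition of Section~\ref{part} for one nucleus at the origin, which we put in $\cI$. For each intermediate $j$ with $|x_j|\le Z^{-1/4}$, take a real $\gamma_j$ from Theorem~\ref{sc2} with $W=\phi$ and $f^2=\phi(x_j)$. Summing over these $j$, define
\[
\Gamma_0=\sum\psi_j\gamma_j\psi_j\otimes1_{\C^2},\qquad\chi^2=\sum\psi_j^2 .
\]
Then $\Gamma_0\le\chi^2\le1-\theta_r^2$. Moreover $\chi^2=1-\theta_r^2$ for $|x|\le Z^{-1/4}/2$, and $\chi=0$ for $|x|\ge2Z^{-1/4}$.

Since $f^{19/5}\ell_j^{9/5}\le CZ^{19/10}\ell_j^{-1/10}$, summing over dyadic scales gives
\begin{equation}\label{out}
T_0(\Gamma_0)-\int\phi\rho_0\le-L\int\phi^{5/2}+Z^2w_\Lambda+CZ^2\Lambda^{-1/10}+CZ^{7/4}.
\end{equation}
The density satisfies $\rho_0\le C\chi^2\phi^{3/2}$ and
\[
|\rho_0-\chi^2\rho^\TF|\le C\phi^{21/20}|x|^{-9/10}.
\]
The right side has $L^1$ norm $CZ^{7/10}$ and $L^{6/5}$ norm $CZ^{13/15}$. The function $(1-\chi^2)\rho^\TF$ has integral at least $cZ^{3/4}$ and $L^{6/5}$ norm $O(Z^{7/8})$. With the Hardy--Littlewood--Sobolev inequality we conclude that for large $Z$
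\begin{equation}\label{dens}
\int(\rho_{\rm in}+\rho_0)\le Z,\qquad\cD(\rho_{\rm in}+\rho_0-\rho^\TF)=o(Z^2).
\end{equation}

\emph{Adapting them to the field.} Put $t=M^{1/2}\Lambda^{-1/4}r$, so that $t\le r/100$. Choose smooth $\zeta_0,\zeta_1,\dots$ with
\[
\sum\zeta_i^2=1,\qquad\sum|\nabla\zeta_i|^2\le Ct^{-2}1_{\cB(3r)} .
\]
We require that $\zeta_0=0$ on $\cB(2r)$, and that the other $\zeta_i$ be supported in balls $Q_i$ of radius $t$ with bounded overlap. Let $a_0=0$, and let $a_i$ be the mean of $A_Z$ over $Q_i$. Define
\[
\Gamma_1=\sum_i\zeta_ie^{-ia_i\cdot x}\,\Gamma_0\,e^{ia_i\cdot x}\zeta_i .
\]
Then $\Gamma_1\le1-\theta_r^2$, and $\Gamma_1$ has the density $\rho_0$. Because $\Gamma_0$ is real and does not depend on spin, no terms linear in the field appear in
\[
T_{A_Z}(\Gamma_1)=T_0(\Gamma_0)+\int\rho_0\sum_i\big(|\nabla\zeta_i|^2+\zeta_i^2|A_Z-a_i|^2\big).
\]
We have $\rho_0\le C(Z/r)^{3/2}$, and $\rho_0=0$ on $\cB(r/2)$. By Poincar\'e's inequality on each $Q_i$, the last integral is at most
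\begin{equation}\label{gauge}
C(Z/r)^{3/2}\big(r^3t^{-2}+t^2F_{\{|x|>r/4\}}(A_Z)\big)=CZ^2\big(M^{-1}+MF_{\{|x|>\Lambda/4\}}(A)\big).
\end{equation}

The sum $\Gamma_{\rm in}+\Gamma_1$ is a density matrix with density $\rho=\rho_{\rm in}+\rho_0$. By Lieb's variational principle \cite{L}, for every integer $N\ge\int\rho$ the energy of the atom with $N$ electrons is at most
\[
T_{A_Z}(\Gamma_{\rm in}+\Gamma_1)-\int\phi\rho-\cD(\rho^\TF)+\cD(\rho-\rho^\TF)+bZF(A_Z).
\]
Insert \eqref{in}--\eqref{gauge} and use $\Lambda^{-1/10}\le1/M$.
\end{proof}

We now define
\begin{equation}\label{S}
S(b)=\text{the infimum of the right side of \eqref{trial} over all }M,\Lambda,A,\Gamma .
\end{equation}
This is a concave nondecreasing function with values in $[-\infty,\infty)$. Hydrogenic formulas of this kind for the Scott term appear in \cite{SS,EFS3}.

\section{Lower bound: Proof of Theorem~\ref{lower}}

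Fix $b>b'>b_c$ and $\delta=(b-b')/10$. Constants $C$ may depend on $b$ and $b'$. Let $M$ be large, let $\Lambda_0=(10M)^{10}$, and let $m$ be a large integer. The symbol $o(\cdot)$ refers to $Z\to\infty$ with $b,b',M,m$ fixed, and is uniform in everything else.

We may assume $\nabla\cdot A=0$, and we drop $A$ from the notation $F_\Omega(A)$. Let $\Gamma$ be the one-particle density matrix of $\Psi$.

\medskip
\emph{Step 1. Localization.} Let $\cI$ be the set of nuclei with $d_k\ge Z^{-1/2}$, and let $\cC$ consist of the others. Consider the $m$ values $\Lambda=8^i\Lambda_0$, $1\le i\le m$, and put $r=\Lambda/Z'$. For large $Z$ we have $2r\le Z^{-1/2}$, so the shells $R_k+\Sigma_r$ are disjoint for different $k\in\cI$ and different $i$. We can therefore fix $\Lambda$ such that
\begin{equation}\label{pigeon}
\sum_{k\in\cI}F_{R_k+\Sigma_r}\le F/m .
\end{equation}

Use the partition of Section~\ref{part}, and put
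\[
\Theta^2=\sum_{j\ \rm near}\psi_j^2,\qquad\Xi^2=\sum_{j\ \rm far}\psi_j^2 .
\]
Let $\chi$ run through $\Theta$, $\Xi$, the $\theta_k$ and the intermediate $\psi_j$. Then $\sum\chi^2=1$ and
\[
I:=\sum|\nabla\chi|^2\le C\max\{d,r\}^{-2}1_{\{d\le3\}} .
\]
Corollary~\ref{onebody} and the IMS formula give
\begin{equation}\label{start}
\cE\ge\sum_\chi\cP(\chi)+bZF-K\big(\cD(\rho^\TF)+CZ^{3/2}\big)+c_1\sum_kg(d_k),
\end{equation}
where
\[
\cP(\chi)=T_A(\chi\Gamma\chi)-\int\big(u(d)1_{\{d<1\}}+I\big)\chi^2\rho .
\]

\medskip
\emph{Step 2. Far from the nuclei.} On the support of $\Xi$ the potential is at most $C1_{\{d\le3\}}$. By \eqref{LLS},
\begin{equation}\label{far}
\cP(\Xi)\ge-CK-\delta Z'F .
\end{equation}

\medskip
\emph{Step 3. Nuclei with a close neighbour.} On the support of $\Theta$ we have $d\le r$, and the nearest nucleus is in $\cC$. For large $M$ we have $I\le Z'^2/\Lambda$. For $k\in\cC$ we have $g(d_k)=Z^2/d_k\ge Z^{5/2}$, and therefore
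\[
Z'^2\Lambda^{1/2}+Z'/d_k=o(1)\,g(d_k).
\]
Lemma~\ref{crude}, with $b'$ and the charge $Z'$, gives for large $Z$
\begin{equation}\label{crowd}
\cP(\Theta)\ge-b'Z'\sum_{k\in\cC}F_{\cB(R_k,\min\{d_k,r\})}-\delta Z'F-\frac{c_1}4\sum_{k\in\cC}g(d_k).
\end{equation}

\medskip
\emph{Step 4. The intermediate region.} Put $f_j^2=u(d(x_j))$. By \eqref{TF},
\[
f_j\ell_j\ge c,\qquad f_j^2\ell_j\le CZ,
\]
and $u(d)$ is comparable to $f_j^2$ on $\cB(x_j,2\ell_j)$. Let $R_k$ be a nucleus nearest to $x_j$. We choose a smooth $W_j\ge u(d)+I$ on $\cB(x_j,\ell_j)$ as follows.

If this ball lies in the Voronoi cell of $R_k$, take $W_j=u(|x-R_k|)+C\ell_j^{-2}$.

Otherwise call $j$ \emph{shared}. Then $d(x_j)\ge d_k/2$. The function $u(d)$ is Lipschitz on $\cB(x_j,2\ell_j)$ with constant $Cf_j^2/\ell_j$. Mollify it on the scale $\eta\ell_j$, with $0<\eta<1$, and add $C\eta f_j^2+C\ell_j^{-2}$ to obtain $W_j$.

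In both cases $|\partial^nW_j|\le C_{n,\eta}f_j^2\ell_j^{-|n|}$, and with a universal constant
\[
\int\psi_j^2W_j^{5/2}\le\int\psi_j^2u(d)^{5/2}+Cf_j^3\ell_j+C\eta f_j^5\ell_j^3\,1_{\{j\ \rm shared\}} .
\]
Summing over dyadic scales $t\in[d_k/2,2]$ and using \eqref{TF}, we get
\[
\sum_{j\ \rm shared}f_j^5\ell_j^3\le C\sum_k\big(\min\{Z^{7/3},d_k^{-7}\}+Z^{5/4}\big)\le C\sum_kg(d_k)+CKZ^{5/4}.
\]
We fix a universal $\eta$ so small that the shared balls cost at most $\frac{c_1}4\sum_kg(d_k)+CKZ^{5/4}$.

Apply Theorem~\ref{sc1} with $\beta'$ equal to $\delta Z'$ divided by the overlap constant. The errors satisfy
\[
f_j^3\ell_j+f_j^{4-\varepsilon}\ell_j^{2-\varepsilon}\le CZ^{2-\varepsilon/2}\ell_j^{-\varepsilon/2},
\]
so their sum is at most $CKZ^2\Lambda^{-\varepsilon/2}$.

For the main terms, note that the intermediate $\psi_j$ satisfy $\sum\psi_j^2\le1_{\{d<3\}}-\sum_\cI\theta_k^2$. Moreover, by \eqref{TF},
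\[
\int_{\{d<3\}}u(d)^{5/2}\le K\Big(\int\phi^{5/2}+CZ^{11/6}\Big),\qquad L\int\theta_k^2u(d)^{5/2}=Z'^2w_\Lambda+o(Z^2).
\]
Hence, summing over the intermediate $j$,
\begin{equation}\label{mid}
\begin{split}
\sum_j\cP(\psi_j)\ge{}&-KL\int\phi^{5/2}+|\cI|Z'^2w_\Lambda-KZ^2\big(C\Lambda^{-\varepsilon/2}+o(1)\big)\\
&-\delta Z'F-\frac{c_1}4\sum_kg(d_k).
\end{split}
\end{equation}

\medskip
\emph{Step 5. Isolated nuclei.} Let $k\in\cI$. Move $R_k$ to the origin and dilate lengths by the factor $Z'$. Cut off the dilated field at the radius $\Lambda$ as in \eqref{cut}, and call the result $A_k$. Let $\Gamma_k$ be the dilated and gauge transformed density matrix. Put
\[
J_k=J_{b'}(A_k,\theta_\Lambda\Gamma_k\theta_\Lambda),\qquad N_k=\tr\theta_\Lambda\Gamma_k\theta_\Lambda .
\]
Since $u\le Z'/t$ and $I\le CZ'^2\Lambda^{-2}$,
\[
\cP(\theta_k)\ge Z'^2\big(J_k-b'F(A_k)-C\Lambda^{-2}N_k\big).
\]
By \eqref{J} we have $N_k\le\Lambda(J_k+C\Lambda^{1/2})$. Together with \eqref{cut} this gives
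\begin{equation}\label{iso}
\cP(\theta_k)\ge Z'^2\big((1-C/\Lambda)J_k-C\Lambda^{-1/2}\big)-b'Z'F_{\cB(R_k,r)}-CZ'F_{R_k+\Sigma_r}.
\end{equation}

\medskip
\emph{Step 6. Summation.} The balls in \eqref{crowd} and \eqref{iso} are disjoint and lie in $\{d<r\}$. Inserting \eqref{pigeon} and \eqref{far}--\eqref{iso} into \eqref{start}, we obtain
\begin{equation}\label{master}
\begin{split}
\cE\ge{}&K\big(E^\TF-CZ^2\Lambda_0^{-\varepsilon/2}-o(Z^2)\big)+Z'^2\sum_{k\in\cI}\big((1-C/\Lambda)J_k+w_\Lambda\big)\\
&+\frac{c_1}2\sum_kg(d_k)+\big(bZ-3\delta Z'-CZ'/m\big)F-b'Z'F_{\{d<r\}} .
\end{split}
\end{equation}
We take $M$ so large that $C/\Lambda\le1$, and we use \eqref{master} twice.

First let $K=1$, and fix $M$ and a large $m$. The field terms are then nonnegative for large $Z$, and $J_1\ge-C\Lambda^{1/2}$ by \eqref{J}. Thus $(E_1(Z,bZ)-E^\TF)/Z^2$ is bounded below. By Proposition~\ref{upper}, $S(b)>-\infty$. Since $b>b_c$ was arbitrary, $S$ is finite on $(b_c,\infty)$. Being concave, it is continuous there.

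Now let $K$ be arbitrary. The data $M,\Lambda,A_k,\Gamma_k$ are admissible in \eqref{S}. With \eqref{cut} this gives
\[
J_k\ge S(b')-w_\Lambda-C_0/M-CMZ'^{-1}F_{R_k+\Sigma_r}.
\]
By \eqref{pigeon}, the term in \eqref{master} that contains the sum over $\cI$ is therefore at least
\[
|\cI|Z'^2\big(S(b')-C/M\big)-CMZ'F/m .
\]
For $k\in\cC$ and large $Z$ we have $\frac{c_1}4g(d_k)\ge Z'^2S(b')$. So every nucleus contributes at least $Z'^2(S(b')-C/M)$, and $\frac{c_1}4\sum_kg(d_k)$ is left over.

Given $\epsilon$, choose the parameters in this order:
\begin{enumerate}
\item $b'$ with $S(b')\ge S(b)-\epsilon/3$;
\item $M$ with $C/M+C\Lambda_0^{-\varepsilon/2}\le\epsilon/3$;
\item $m$ with $C(1+M)/m\le\delta$.
\end{enumerate}
For large $Z$ we have $bZ-4\delta Z'\ge\max\{b'Z',bZ/2\}$. The remaining field terms are then at least
\[
\frac{bZ}2F_{\{d\ge r\}}\ge\frac\beta4\int_{d\ge r}B^2 .
\]
This proves Theorem~\ref{lower} with $c=c_1/4$ and $\Lambda_*=8^m\Lambda_0$. \qed

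\begin{proof}[Proof of Theorem~\ref{main}]
For $b>b_c$ the lower bound is contained in Theorem~\ref{lower}. For the upper bound, approximate an atomic state and its vector potential by compactly supported ones, and place $K$ copies far apart. This gives $E_K\le KE_1$, and likewise for neutral systems. Now apply Proposition~\ref{upper} and \eqref{S}.

Let $b<b_c$. By \eqref{bc} there are $A$ and orthonormal $f_1,\dots,f_N\in\ker D_A$ with
\[
\sum_j\langle f_j,|x|^{-1}f_j\rangle>b\int B^2 .
\]
Their Slater determinant has no kinetic energy, and its electron repulsion is finite and independent of $Z$. So for large $Z$ its total energy at one nucleus is negative. Contracting all lengths by a factor $\lambda$ multiplies this energy by $\lambda$. Hence $E_1=-\infty$, and then $E_K=-\infty$.
\end{proof}

\appendix
\section{Bounds on the critical coupling}\label{app}

\begin{proposition}
The critical value $\kappa_c=(8\pi b_c)^{-1}$ of $Z\alpha^2$ satisfies
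\[
0.68<\tfrac9{16}\sqrt{3/2}\le\kappa_c\le\tfrac98\pi^2 .
\]
\end{proposition}

\begin{proof}
The upper bound is that of Loss and Yau \cite{LY}. Their zero mode has $|f|^2=\pi^{-2}(1+x^2)^{-2}$ and $|B|=12(1+x^2)^{-2}$. Thus $\langle f,|x|^{-1}f\rangle=2/\pi$ and $\int B^2=18\pi^2$.

For the lower bound let $\Pi=-i\nabla+A$. We use that the negative eigenvalues $e_j$ of $\Pi^2-U$, with $U$ a Hermitian matrix potential, satisfy
\begin{equation}\label{half}
\sum_j|e_j|^{1/2}\le\frac1{8\sqrt3\,\pi}\int\tr_{\C^2}U_+^2 .
\end{equation}
This follows by the lifting argument of \cite{LW}, in which one component of $A$ is gauged away at each step. The one-dimensional operator-valued inequalities with exponents $\frac12$, $1$ and $\frac32$ hold with $2$, $2/\sqrt3$ and $1$ times the semiclassical constant, by \cite{HLW}, \cite{RS} and \cite{LW} respectively. The product of the three semiclassical constants is $1/(32\pi)$.

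In a finite-dimensional subspace of $\ker D_A$, choose an orthonormal basis $f_j$ that diagonalizes the form $\|\Pi f\|^2$. On this subspace the form of $\frac34\Pi^2+\sigma\cdot B$ equals that of $-\frac14\Pi^2$. The min-max principle and \eqref{half} give
\[
\sum_j\|\Pi f_j\|\le2\Big(\frac43\Big)^{3/2}\frac1{8\sqrt3\,\pi}\int B^2=\frac2{9\pi}\int B^2 .
\]
In any orthonormal frame a zero mode satisfies $|\Pi_1f|\le|\Pi_2f|+|\Pi_3f|$. Taking the first direction along $\nabla|f|$ yields the refined Kato inequality $|\nabla|f||^2\le\frac23|\Pi f|^2$, as in \cite{FL}. Finally, $\langle f,|x|^{-1}f\rangle\le\|\nabla|f|\|\,\|f\|$. Hence $b_c\le\sqrt{2/3}\cdot2/(9\pi)$.
\end{proof}

\end{document}
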